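\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{definition}{Definition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\as}{as}

\title{The structure of large non-averaging sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an inverse theorem, with polynomial bounds, for the Erd\H{o}s--Straus problem on non-averaging sets. This answers a stability question of Pham and Zakharov. Large non-averaging subsets of $\{1,\dots,n\}$ need not resemble either of the two known constructions, which come from convex curves and convex surfaces. We show that they are always built from \emph{necklaces}: projections of three-dimensional lattice polytopes, arranged along a convex curve. The proof also removes the $o(1)$ from the Pham--Zakharov bound in every dimension. In dimensions $d\ge3$ we obtain an asymptotic formula for the largest non-averaging set in a dilated convex body, and we determine the limit shapes of the extremal sets.
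\end{abstract}

\maketitle

\section{Introduction}

A finite set $A\subset\R^d$ is \emph{non-averaging} if none of its elements is the arithmetic mean of a nonempty set of its other elements. Erd\H{o}s and Straus \cite{EStr,Str} asked for the maximum size $h(n)$ of such a set inside $[n]=\{1,\dots,n\}$.

After work of Straus \cite{Str} and Abbott \cite{Abb}, Bosznay \cite{Bosz} proved that $h(n)\gg n^{1/4}$. The upper bound $O(n^{2/3})$ of \cite{EStr} was lowered to $O(\sqrt{n\log n})$ by Erd\H{o}s and S\'ark\"ozy \cite{ES}, and to $O(\sqrt n)$ and then $n^{\sqrt2-1+o(1)}$ by Conlon, Fox and Pham \cite{CFP1,CFP}. Pham and Zakharov \cite{PZ} found the exponent. They proved that a non-averaging subset of a box $B\subset\Z^d$ has at most $|B|^{\alpha_d+o(1)}$ elements, where
\[
\alpha_1=\tfrac14,\qquad \alpha_d=\tfrac{d-1}{d+1}\quad(d\ge2).
\]
They asked for a more precise bound, and for a stability theorem describing the extremal sets.

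There is a natural candidate for such a theorem. Two constructions of size $\gg n^{1/4}$ are known (see \cite{PZ}). As in Behrend's construction \cite{Beh}, both project a set of lattice points in convex position to the integers, one from $\Z^2$ and the other from $\Z^3$. One might expect every large non-averaging set to come from one of the two.

To make this precise, we measure the room occupied by a finite set $X\subset\Z^d$ by
\[
\|X\|=|\conv(X-X)\cap\Z^d|.
\]
This is comparable to the volume of $\conv X$ unless $X$ lies in a hyperplane. By a theorem of Andrews \cite{And}, a set in convex position satisfies $|X|\ll\|X\|^{\alpha_d}$.

\begin{definition}
A set $X\subset\Z^d$ is an \emph{$M$-lift} of $Y\subset\Z^\ell$ if $\|X\|\le M|X|^{1/\alpha_d}$ and some affine map $\Z^d\to\Z^\ell$ restricts to a bijection $X\to Y$ which is a Freiman isomorphism of every order $k\le |X|/M$.
\end{definition}

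The last condition says that two sums of $k$ elements of $X$ are equal whenever the sums of their images are. The known constructions have $O(1)$-lifts in convex position. We show that they are the two ends of a much larger family.

\begin{definition}
An \emph{$M$-bead} is a subset of $\Z^2$ which has an $M$-lift to $\Z^3$ in convex position. An \emph{$M$-necklace} is a union of $M$-beads, each of which is strictly separated by a line from the union of the others.
\end{definition}

The beads of a necklace may have different sizes and unrelated lifts. A convex lattice polygon gives a necklace whose beads are single points, while the three-dimensional construction corresponds to a single bead. Our main result says that necklaces account for all large non-averaging sets.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $A\subseteq[n]$ be non-averaging and let $M\ge2$. After deleting at most $n^{1/4}/M$ elements, one can partition $A$ into at most $M^C$ sets, each of which has an $M^C$-lift to $\Z^2$ that is an $M^C$-necklace. Moreover, $|A|\le Cn^{1/4}$.
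\end{theorem}

Since the dependence on $M$ is polynomial, the theorem has content for all sets of size at least $n^{1/4-c}$. Beads of intermediate size cannot be avoided: the natural stability statement is false by a power of $n$.

\begin{theorem}\label{thm:example}
For every $n$ there is a non-averaging set $A\subseteq[n]$ with $|A|\gg n^{1/4}$ such that, for every $M\ge1$, each subset of $A$ with an $M$-lift in convex position has $O(Mn^{5/24})$ elements.
\end{theorem}

Necklaces are a phenomenon of dimensions one and two. In higher dimensions, a large non-averaging set is essentially a bounded union of vertex sets of polytopes.

\begin{theorem}\label{thm:high}
For $d\ge3$ there is $C=C(d)$ with the following property. Let $A\subset\Z^d$ be non-averaging and let $M\ge2$. There is $A'\subseteq A$ with $|A\setminus A'|\le\|A\|^{\alpha_d}/M$ such that every point of $A'$ lies in a closed half-space $H$ with
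\[
|A'\cap H|\le M^C\quad\text{and}\quad\Vol(H\cap\conv A')\le M^C.
\]
Consequently $A'$ is a union of at most $2M^C$ sets in convex position, and $|A|\ll\|A\|^{\alpha_d}$.
\end{theorem}

This description is local enough to yield an asymptotic formula. For a convex body $L\subset\R^d$, let $\as_L$ be its affine surface area measure. This is the measure on $\partial L$ whose density is the generalized Gauss curvature raised to the power $1/(d+1)$; see \cite[Section 10.5]{Sch}. Let $\as(L)$ be its total mass, and let $\as^*(K)$ be the supremum of $\as(L)$ over convex bodies $L\subseteq K$.

\begin{theorem}\label{thm:asymp}
For $d\ge3$ there is $\kappa_d\in(0,\infty)$ such that, for every convex body $K\subset\R^d$, the largest non-averaging subset of $K\cap r^{-1}\Z^d$ has size
\[
(\kappa_d+o(1))\,\as^*(K)\,r^{d\alpha_d}\qquad(r\to\infty).
\]
If $A_r\subseteq K\cap r^{-1}\Z^d$ are non-averaging sets of this asymptotic size, then every weak limit point of the measures $r^{-d\alpha_d}\sum_{a\in A_r}\delta_a$ equals $\kappa_d\as_L$ for some convex body $L\subseteq K$ with $\as(L)=\as^*(K)$.
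\end{theorem}

For instance, by the affine isoperimetric inequality, the extremal sets in a ball equidistribute on its boundary sphere. Theorem \ref{thm:asymp} is an analogue of a theorem of B\'ar\'any and Prodromou \cite{BP} on convex lattice polygons. We do not determine $\kappa_d$, and we do not know whether $h(n)/n^{1/4}$ converges. We also note that Theorem \ref{thm:main} gives a necessary condition only, since an arbitrary necklace need not be non-averaging.

We now outline the proofs. We use the Pham--Zakharov bound as a black box, together with the structure theorem for subset sums from \cite{CFP}. The density increment of \cite{PZ} keeps a small part of $A$ at each step. For an inverse theorem we must keep almost all of $A$ through an unbounded number of steps, so the losses have to be summable.

The arithmetic input is a dichotomy, Proposition \ref{prop:lift}. A nearly extremal non-averaging set is either close to convex position, or it is the projection of a set that occupies much less room in one more dimension. The second alternative is impossible for $d\ge3$. In that case we apply the first alternative inside small caps of the convex hull. This shows that if all points lie in caps of volume $v$, then almost all of them lie in caps of volume $v^{1-\eps}$.

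In the plane, the second alternative can occur in any cap and at any scale, and this is where beads come from. We split the set recursively into caps and record in each cap the best lift found so far. The quality of that lift, relative to the size of the cap, bounds the loss at the current step. It also grows geometrically along every branch, which makes the losses summable.

\medskip
\noindent\emph{Structure of the paper.} Section \ref{sec:convex} contains the geometric lemmas and Section \ref{sec:structure} the dichotomy. Theorems \ref{thm:main}--\ref{thm:high} are proved in Section \ref{sec:nonav}, and Theorem \ref{thm:asymp} in Section \ref{sec:asymp}.

\medskip
\noindent\emph{Notations.} Implied constants, and the small positive constants $c,c_1,\dots$, may depend on the dimension. We write $t_+=\max(t,0)$. For a finite set $A$, $sA$ is the $s$-fold sumset and $\Sigma(A)$ is the set of subset sums. A set is \emph{full-dimensional} if it lies in no hyperplane. The \emph{width} of a linear functional $u$ on a compact set $K$ is $\max_Ku-\min_Ku$. A \emph{cap} of a convex body is its intersection with a closed half-space, and the \emph{base} of the cap is its intersection with the bounding hyperplane.

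\section{Convex geometry lemmas}\label{sec:convex}

Call a convex body in $\R^d$ \emph{solid} if its set of lattice points is full-dimensional. We use the following standard facts.

\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} If $X\subset\Z^d$ is full-dimensional, then $\|X\|\asymp\Vol(\conv X)\asymp\Vol(\conv(X-X))$. In particular, every set $Y$ of lattice points in a solid body $K$ has $\|Y\|\ll\Vol(K)$. Any finite $X\subset\Z^d$ can be moved by an affine automorphism of $\Z^d$ into a box with $O(\|X\|)$ lattice points \cite{BV}.
\item\label{G2} If $K'\subseteq K$ are convex, and $u$ has width $1$ on $K$ and width $\delta$ on $K'$, then $\Vol(K')\le d\delta\Vol(K)$.
\item\label{G3} (Economic cap covering \cite{BL,Bar}.) For a convex body $K$ and $0<w\le2\Vol(K)$, there are $O((\Vol(K)/w)^{\alpha_d})$ convex subsets of $K$, each of volume $O(w)$, such that every cap of volume at most $w$ is contained in one of them. Here $d\ge2$. We call these sets \emph{$w$-cells}.
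\item\label{G4} (Flatness; see \cite{KL}.) If a convex body has no interior lattice point, then some nonzero integer functional has width $O(1)$ on it.
\end{enumerate}

By \ref{G1}, the Pham--Zakharov bound \cite[Theorem 2]{PZ} says that every non-averaging $X\subset\Z^d$ satisfies
\begin{equation}\label{eq:PZ}
|X|\le\|X\|^{\alpha_d+o(1)}.
\end{equation}
If $d\ge2$ and $X$ lies in a hyperplane, the same holds with the smaller exponent $\alpha_{d-1}$. Thus, if $Y\subset\Z^d$ is non-averaging and $\|Y\|\ll w$, then for every convex set $D$,
\begin{equation}\label{eq:PZloc}
|Y\cap D|\ll w^{o(1)}\bigl(\Vol(D)^{\alpha_d}+w^{\alpha_{d-1}}\bigr).
\end{equation}

The first lemma turns convexity on average into a uniform statement.

\begin{lemma}\label{lem:prune}
Let $Y$ be a finite subset of a convex body $K\subset\R^d$, let $T\ge1$ and let $0<\delta<1$. Suppose that for each $a\in Y$ there is a functional $u_a$ of width $1$ on $K$ with $\sum_{x\in Y}u_a(x-a)_+\le T$. Then one can delete $O(\delta^{-d}T)$ points so that $u_a(x-a)\le\delta$ for all remaining $a$ and $x$.
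\end{lemma}

\begin{proof}
Width on $K$ is a norm on functionals. Take a $\delta/4$-net of size $O(\delta^{1-d})$ in its unit sphere. For each $u$ in the net, delete the $\lfloor2T/\delta\rfloor+1$ points of $Y$ at which $u$ is largest. Suppose that $a$ and $x$ remain and $u_a(x-a)>\delta$. Choose $u$ in the net within $\delta/4$ of $u_a$. Every point $y$ deleted for $u$ has $u_a(y-x)\ge-\delta/4$, and hence $u_a(y-a)>\delta/2$. These points contribute more than $T$ to the sum, a contradiction.
\end{proof}

The next two lemmas show that few points lie in degenerate parts of the boundary.

\begin{lemma}\label{lem:solid}
Let $d\ge3$ and $w\ge1$. Let $Y\subset\Z^d$ be full-dimensional and non-averaging, and put $K=\conv Y$. Then $O(\Vol(K)^{\alpha_d}w^{-c})$ points of $Y$ lie in non-solid caps of $K$ of volume at least $w$.
\end{lemma}

\begin{proof}
Enlarge such a cap by moving its base, doubling the volume each time, until it becomes solid. This happens at the latest when it equals $K$. We obtain a non-solid cap $D$ containing the original one, and a solid $w'$-cell $E\supseteq D$, where $w'\ge w$ is a power of two and $\Vol(D)\asymp w'$.

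The lattice points of $D$ lie in a hyperplane, which cuts $D$ into at most two parts. By \ref{G4}, some nonzero integer functional has width $O(1)$ on the larger part. By \ref{G2}, it has width $O(1)$ on $E$. So $Y\cap E$ lies in $O(1)$ hyperplanes, and $|Y\cap E|\ll (w')^{\alpha_{d-1}+o(1)}$. Now sum over the cells and over $w'$ using \ref{G3}.
\end{proof}

Given a Euclidean structure on $\R^d$, call a unit vector $u$ \emph{$\delta$-supporting} for $Y$ at $a$ if $u\cdot(x-a)\le\delta$ for all $x\in Y$. The proof of the next lemma views a convex set from its outer parallel surface, a device of Dudley \cite{Dud}.

\begin{lemma}\label{lem:corner}
Let $d\ge3$, and let $Y$ be a non-averaging set of lattice points in a solid body $E$ of volume $O(w)$. Choose a Euclidean structure in which all widths of $E$ are $\asymp1$. Let $w^{-c}\le\delta\le1$ and $\gamma>0$. Then the number of $a\in Y$ at which there are two $\delta$-supporting vectors $u,u'$ with $|u-u'|\ge\gamma$ is $O_\gamma(\delta^{1/4}w^{\alpha_d+o(1)})$.
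\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. Call the points in question \emph{corners}. By \eqref{eq:PZloc}, if $c$ is small and $\sigma\ge\delta^d$, then a convex set of Euclidean volume $O(\sigma)$ contains $O(\sigma^{\alpha_d}w^{\alpha_d+o(1)})$ points of $Y$.

Put $t=\delta^{1/4}$ and $L=\conv Y$. If $|u+u'|\le t^2$ at some corner, then $Y$ lies in a slab of width $O(t^2)$, and we are done because $\alpha_d\ge1/2$. Otherwise, at each corner $a$, every unit vector on the shorter arc from $u$ to $u'$ is $2t^2$-supporting. Consider the points $z=a+y$ such that $1\le|y|\le1+t^2$ and $y/|y|$ is within $t$ of this arc. They form a set of volume $\gg_\gamma t^d$, and all of them lie in the shell
\[
\{z:\operatorname{dist}(z,L)=1+O(t^2)\}.
\]
By Steiner's formula, the shell has volume $O(t^2)$. For $z$ in the shell, the points of $L$ within $1+t^2$ of $z$ lie in a cap of a ball, of height $O(t^2)$ and volume $O(t^{d+1})$. Hence each $z$ arises from $O(t^{d-1}w^{\alpha_d+o(1)})$ corners. Double counting gives $O_\gamma(tw^{\alpha_d+o(1)})$ corners.
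\end{proof}

Finally, we need a classical inequality for polygons.

\begin{lemma}\label{lem:caps}
If $D_1,D_2,\dots$ are caps of a convex polygon $G$ with disjoint interiors, then $\sum_i\Vol(D_i)^{1/3}\ll\Vol(G)^{1/3}$.
\end{lemma}

\begin{proof}
Normalize $G$ affinely to have area $1$ and perimeter $O(1)$. If the arc of $\partial G$ bounding $D_i$ has length $l_i$ and turns through the angle $\phi_i$, then $\Vol(D_i)\le l_i^2\phi_i$. Since $\sum l_i\ll1$ and $\sum\phi_i\le2\pi$, H\"older's inequality finishes the proof.
\end{proof}

\section{Structure theorem}\label{sec:structure}

We use the structure theorem of Conlon, Fox and Pham \cite[Theorem 1.5]{CFP}, in the multidimensional version of \cite[Theorem 3]{PZ}. We have made the progression symmetric, which affects only the constant $c$.

\begin{theorem}\label{thm:CFP}
Fix $\ell$ and $\beta$. There is $c>0$ such that the following holds for large $m$. Let $A\subseteq[m^\beta]^\ell$ have size $m$, and let $m^{1/2}\le s\le m^{0.99}$. Then there are sets $A'\subseteq\hat A\subseteq A$ with $|A'|\le s$ and $|A\setminus\hat A|\ll s\log m$, an integer $e=O(1)$, a symmetric box $Q\subset\R^e$ and a homomorphism $\phi:\Z^e\to\Z^\ell$ with these properties: $\hat A\subseteq\phi(Q\cap\Z^e)$, the map $\phi$ is injective on $csQ\cap\Z^e$, and $\Sigma(A')$ contains a translate of $\phi(csQ\cap\Z^e)$.
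\end{theorem}

During the proofs we use a version of lifts that is inherited by subsets.

\begin{definition}
A set $Z\subset\Z^{\ell+1}$ is a \emph{$\tau$-cover} of $Y\subset\Z^\ell$ if some affine map $\Z^{\ell+1}\to\Z^\ell$ of rank $\ell$ takes $Z$ bijectively onto $Y$, and its linear part kills no nonzero lattice point of $\tau\conv(Z-Z)$.
\end{definition}

Such a map is a Freiman isomorphism of every order $k\le\tau$. Also, the chords of $\conv(Z-Z)$ parallel to the kernel have lattice length at most $2/\tau$. So by \ref{G1},
\begin{equation}\label{eq:cover}
\|Z\|\ll\|Y\|/\tau\qquad\text{if $Z$ is full-dimensional.}
\end{equation}

Write $\beta_d=1/\alpha_d$, so that $\beta_1,\beta_2,\beta_3,\beta_4$ are $4,3,2,5/3$. The goal of this section is the following dichotomy.

\begin{prop}\label{prop:lift}
Let $A\subset\Z^\ell$ be a non-averaging set of sufficiently large size $m$, with $\|A\|\le m^{\beta_\ell+1/(4\ell^2)}$. Then there are $A^*\subseteq A$ with $|A\setminus A^*|\le m^{0.96}$ and a number $T\ge m^{0.96}$ such that the following hold.
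\begin{enumerate}[label=\textup{(\alph*)}]
\item For each $a\in A^*$ there is a functional $u$ of width $1$ on $A^*$ with $\sum_{x\in A^*}u(x-a)_+\le T$.
\item If $T>m^{0.96}$, then $\ell\le2$, and for every $\lambda\ge2$ one can delete at most $m/\lambda$ points from $A^*$ so that the rest has a full-dimensional $(cT/\lambda)$-cover.
\end{enumerate}
\end{prop}

Steps 1 and 4 below adapt two ideas used in \cite{CFP,PZ}: preprocessing the set to make it stable, and rounding points of a zonotope to subset sums.

\begin{proof}
By \ref{G1}, we may assume that $A$ lies in a box $\prod[n_i]$ with $O(\|A\|)$ points. Put $s=\lfloor m^{0.9}\rfloor$ and $r=m^{0.95}$. Note that $|sA|\ll s^\ell\|A\|$.

\medskip\noindent\textbf{Step 1: the lift.}
As long as we can halve the size of the $s$-fold sumset by deleting at most $2r$ elements, we do so. After $O(\log m)$ rounds we reach a set $A_1$ such that
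\begin{equation}\label{eq:stable}
|sA_2|\ge|sA_1|/2\quad\text{whenever $A_2\subseteq A_1$ and $|A_1\setminus A_2|\le2r$.}
\end{equation}
Apply Theorem \ref{thm:CFP} to $A_1\times\{1\}\subset\Z^{\ell+1}$, and write $\hat A=A^*\times\{1\}$. Then $|A\setminus A^*|\ll r\log m$, as required.

Let $X$ be the preimage of $\hat A$ in $Q\cap\Z^e$, translated so that it contains $0$. Let $X'\subseteq X$ correspond to $A'$. Identify the lattice points in the linear span of $X$ with $\Z^d$. The last coordinate of $\phi$ vanishes on $\Z^d$, so $\phi$ induces a homomorphism $\pi:\Z^d\to\Z^\ell$ which maps $X$ bijectively onto a translate of $A^*$. In particular, $X$ is non-averaging. Put
\[
\Gamma=\ker\pi\subseteq\Z^d,\qquad\Omega=\conv(X-X)\subseteq2Q.
\]
The last coordinate of a subset sum counts its summands. Hence, after halving $c$, there is $k\le s$ such that for every $v\in cs\Omega\cap\Z^d$ some $k$-element set $S_v\subseteq X'$ satisfies
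\begin{equation}\label{eq:absorb}
\sum_{x\in S_v}x\equiv v+\sum_{x\in S_0}x\pmod\Gamma.
\end{equation}
These vectors $v$ are distinct modulo $\Gamma$. There are at least $|X|>s$ of them, so $k\ge2$. By the Minkowski--van der Corput theorem,
\begin{equation}\label{eq:count}
s^d\Vol(\Omega)\ll|cs\Omega\cap\Z^d|\le|sA_1|\ll s^\ell\|A\|.
\end{equation}

\medskip\noindent\textbf{Step 2: the dimension.}
By \eqref{eq:PZ}, the set $A^*$ is too large to lie in a hyperplane. So $\pi$ has rank $\ell$ and $d\ge\ell$. By \eqref{eq:count} we have $\|X\|\ll s^{\ell-d}\|A\|$, and \eqref{eq:PZ} applied to $X$ gives
\[
\beta_d+0.9d\le\beta_\ell+0.9\ell+\tfrac14+o(1).
\]
The sequence $\beta_d+0.9d$ begins with $4.9,\,4.8,\,4.7$ and then increases in steps larger than $0.56$. Therefore either $d=\ell$, or $\ell<d\le3$. In the second case $\|X\|\ll m^{\beta_d+1/2}=m^{\beta_{d-1}-1/2}$, so that
\begin{equation}\label{eq:hyper}
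\text{every hyperplane contains $o(m)$ points of $X$.}
\end{equation}

\medskip\noindent\textbf{Step 3: the bulk of $X$.}
Let $\B\subset\R^d$ be the symmetric convex body with support function
\[
h_\B(u)=\frac1{|X|}\min_{t\in\R}\sum_{x\in X}|u(x)-t|.
\]
We claim that
\begin{equation}\label{eq:bulk}
\Omega\subseteq O(m/r)\,\B.
\end{equation}
Let $u$ have width $1$ on $X$. Suppose that $X_2=\{x\in X:|u(x)-t|\le\eta\}$ misses at most $r$ points of $X$. Then \eqref{eq:stable} and \eqref{eq:count} give $|sX_2|\gg s^d\Vol(\Omega)$. On the other hand, $\Omega$ contains $d$ independent lattice vectors, so $d\Omega$ contains a fundamental domain of $\Z^d$. Placing a copy of this domain at each point of $sX_2$ and using \ref{G2}, we get
\[
|sX_2|\le\Vol\bigl((s+d)\Omega\cap\{|u-st|\le s\eta+d\}\bigr)\ll(\eta+1/s)\,s^d\Vol(\Omega).
\]
Thus $\eta\gg1$. It follows that $h_\B(u)\gg r/m$, which is \eqref{eq:bulk}.

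\medskip\noindent\textbf{Step 4: using the non-averaging property.}
For $a\in X$, consider the zonotope $\mathcal Z_a=\sum_{x\in X}[0,1](x-a)$. We claim that
\begin{equation}\label{eq:nodeep}
\gamma+2s\Omega\not\subseteq\mathcal Z_a\qquad\text{for all }\gamma\in\Gamma.
\end{equation}
Suppose that this fails for $\gamma$. The segments indexed by $X'$ sum to a subset of $s\Omega$. Comparing support functions, we see that the sum of the other segments contains $\gamma+s\Omega$. So we can write
\[
\gamma-\sum_{x\in S_0}(x-a)=\sum_{x\in X\setminus X'}c_x(x-a),\qquad0\le c_x\le1.
\]
At a vertex of the polytope of solutions, at most $d$ of the $c_x$ are fractional. Take such a solution and put $U=\{x:c_x=1\}$. Then
\[
v=\gamma-\sum_{x\in S_0\cup U}(x-a)\in d\Omega\cap\Z^d.
\]
Since $|S_v|=|S_0|$, \eqref{eq:absorb} gives $\sum_{x\in S_v\cup U}(x-a)\in\Gamma$. Hence $\pi(a)$ is the mean of $\pi((S_v\cup U)\setminus\{a\})$, which is nonempty because $k\ge2$. This is impossible, as $A$ is non-averaging.

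\medskip\noindent\textbf{Step 5: proof of (a).}
Let $\Gamma_\R$ be the real span of $\Gamma$. Let $\rho$ be the covering radius of $\Gamma$ in $\Gamma_\R$ for the norm with unit ball $\B$, so that $\rho=0$ if $d=\ell$. Fix $a\in X$. Let $\sigma\le1/2$ be the minimum of
\[
\sum_{x\in X}u(x-a)_+\Big/\sum_{x\in X}|u(x-a)|
\]
over nonzero functionals $u$ vanishing on $\Gamma$. The numerator is the support function of $\mathcal Z_a$. So if $o=\frac12\sum_x(x-a)$ is the centre of $\mathcal Z_a$, then $-\sigma o\in\mathcal Z_a+\Gamma_\R$. We also have $\mathcal Z_a\supseteq o+\frac12|X|\B$. Taking a convex combination with weights $\frac1{1+\sigma}$ and $\frac\sigma{1+\sigma}$, we find that $\mathcal Z_a$ contains a translate of $\frac14\sigma|X|\B$ centred on $\Gamma_\R$. By \eqref{eq:bulk} and \eqref{eq:nodeep},
\[
\sigma|X|\le4\rho+O(sm/r)=4\rho+O(m^{0.95}).
\]
Put $T=\max(m^{0.96},8\rho)$. The minimizing functional factors through $\pi$. Scaled to width $1$, it satisfies $\sum_xu(x-a)_+\le\sigma|X|\le T$. This proves (a).

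\medskip\noindent\textbf{Step 6: proof of (b).}
If $T>m^{0.96}$, then $\rho=T/8>0$, so $\ell<d\le3$. By John's theorem, the $\B$-norm is $O(\max_i|u_i|)$ for some $u_1,\dots,u_d$ with $h_\B(u_i)=1$. By Markov's inequality, all but $m/\lambda$ points of $X$ lie in a translate of $O(\lambda)\B$. These points form a set $Z$, which is full-dimensional by \eqref{eq:hyper}. If $d=\ell+1$, then the generator of $\Gamma$ has norm $2\rho$, and $Z$ is the required cover.

Otherwise $\ell=1$ and $d=3$. Let $\gamma_1$ be a shortest nonzero vector of $\Gamma$, of norm $\rho_1$. Let $\rho_2$ be the quotient norm of a generator of $\Gamma/\Z\gamma_1$ in $\R^3/\R\gamma_1$. This generator has a representative of norm at most $\rho_2+\rho_1/2$, so $\rho_1\le2\rho_2$. Hence $\rho\le(\rho_1+\rho_2)/2\le2\rho_2$. The image of $Z$ in $\Z^3/\Z\gamma_1\cong\Z^2$ is therefore the required cover.
\end{proof}

\section{Non-averaging sets}\label{sec:nonav}

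\subsection{Dimension at least three}

In this subsection $d\ge3$ and $\alpha=\alpha_d$. Call a set \emph{$v$-shallow} if each of its points lies in a cap of its convex hull of volume at most $v$.

\begin{lemma}\label{lem:shrink}
There are $\eps,c>0$ such that the following holds for large $v$. Let $Y\subset\Z^d$ be full-dimensional, non-averaging and $v$-shallow. Suppose that $\|Y\|\le V$ and $v\ll V$. Then $Y$ can be made $v^{1-\eps}$-shallow by deleting $O(V^\alpha v^{-c})$ points.
\end{lemma}

\begin{proof}
Fix a small $c_1>0$, and then take $\eps$ sufficiently small. Put $K=\conv Y$ and $w=v^{1+\eps}$.

We first describe how to \emph{clean} a solid body $E\subseteq K$ of volume $O(w)$. Give it a Euclidean structure in which all its widths are $\asymp1$. If $m=|Y\cap E|\le w^{\alpha-c_1}$, delete $Y\cap E$. Otherwise Proposition \ref{prop:lift} applies to $Y\cap E$, and since $d\ge3$ it gives $T=m^{0.96}\le w^{0.97\alpha}$. Then apply Lemma \ref{lem:prune} with $\delta=v^{-3\eps}$. In either case we delete $O(w^{\alpha-c_1})$ points. The remaining set $Y_E$ has an $O(v^{-3\eps})$-supporting vector $u_a$ at each of its points $a$.

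If $\Vol(K)\le w$, clean $E=K$. By \ref{G2}, the result is $O(v^{-3\eps}w)$-shallow, and we are done. So assume that $\Vol(K)>w$.

For each $a\in Y$, take a cap of volume at most $v$ containing $a$, and move its base to get a cap $D_a$ of volume $w$. Delete $a$ if $D_a$ is not solid; Lemma \ref{lem:solid} bounds this loss. Otherwise assign $a$ to a $w$-cell $E\supseteq D_a$. Clean every cell that is used, always starting from the original set $Y\cap E$. This costs $O(V^\alpha w^{-c_1})$ points.

Consider a surviving point $a$ assigned to $E$, and work in the Euclidean structure of $E$. Let $u_a'$ be the unit normal to the base of $D_a$ that points into $D_a$. By \ref{G2}, the height of $D_a$ is $\asymp1$. A parallel cap with $h$ times this height has volume at least $h^dw$, for $h\le1$. Therefore
\[
u_a'\cdot(x-a)\le O(v^{-\eps/d})\ \text{ on }K,\qquad u_a'\cdot(x-a)\le-c_2\ \text{ on the base of }D_a.
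\]
Choose a constant $\gamma>0$ so small that $|u_a-u_a'|<\gamma$ forces $u_a\cdot(x-a)<0$ on the base. Delete $a$ if $|u_a-u_a'|\ge\gamma$. By Lemma \ref{lem:corner} applied to each $Y_E$, this costs $O(V^\alpha v^{-\eps/(4d)+o(1)})$ points in total.

Let $Y'$ be the set of points that survive all deletions, and let $a\in Y'$ be assigned to $E$. A segment from $a$ to a point of $K\setminus D_a$ crosses the base, so $u_a\cdot(x-a)<0$ on $K\setminus D_a$. Thus $u_a$ is $O(v^{-3\eps})$-supporting for all of $Y'$, and the cap $\{x\in\conv Y':u_a\cdot(x-a)\ge0\}$ is contained in $E$. By \ref{G2}, its volume is $O(v^{-3\eps}w)\le v^{1-\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}]
Put $V=\|A\|$, and let $v_1$ be a sufficiently large constant power of $M$. We may assume that $V\ge v_1$. If at any stage the current set lies in a hyperplane, delete all of it. By \eqref{eq:PZ}, this costs $O(V^\alpha v_1^{-c})$ points.

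Start from $v=\Vol(\conv A)$ and apply Lemma \ref{lem:shrink} until $v\le v_1$. The losses sum to $O(V^\alpha v_1^{-c})$. If the convex hull now has volume at most $v_1$, we are done. Otherwise enlarge the cap of each point to volume $v_1$, and delete the points whose caps are not solid, using Lemma \ref{lem:solid}. Each remaining cap contains $O(v_1)$ lattice points. This proves the first assertion.

Now join each $a\in A'$ to the other points of $A'$ in its half-space. The resulting digraph has out-degrees less than $M^C$, so it has a proper colouring with at most $2M^C$ colours. Every colour class is in convex position. Taking $M=2$ and applying Andrews' theorem gives $|A|\ll\|A\|^\alpha$.
\end{proof}

\subsection{The plane}

\begin{theorem}\label{thm:plane}
Let $A\subset\Z^2$ be non-averaging and let $M\ge2$. After deleting at most $\|A\|^{1/3}/M$ points, one can partition $A$ into $M^{O(1)}$ sets which are $M^{O(1)}$-necklaces. Moreover, $|A|\ll\|A\|^{1/3}$.
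\end{theorem}

\begin{proof}
If $A$ is collinear, then $|A|\le\|A\|^{1/4+o(1)}$, and we can either delete $A$ or split it into $M^{O(1)}$ singletons. So assume that it is not. Put
\[
F=\max_{\emptyset\ne Y\subseteq A}|Y|/\|Y\|^{1/3}\ge1,
\]
and let $\theta_0>0$ be a parameter smaller than a suitable absolute constant. Implied constants below do not depend on $F$ or $\theta_0$.

We build a rooted tree. A node is a triple $(D,Y,\tau)$, where $D$ is a convex polygon, $Y\subseteq A\cap D$ is not collinear, and $\tau\ge1$. The polygon may have a distinguished edge, called its base. We write
\[
N=\Vol(D)^{1/3},\qquad\theta=\tau/N,\qquad\eta=\theta^{1/100},
\]
and we measure distances at this node in the norm with unit ball $D-D$. Every node will have the following two properties.
\begin{enumerate}[label=(\roman*)]
\item Either $\tau=1$, or $Y$ has a $\tau$-cover $Z$ with $\|Z\|\le\tau^{5/2}$.
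\item If $D$ has a base, then $Y$ avoids the base, and every point of $Y$ is within distance $\eta^{1/5}$ of $\partial D$.
\end{enumerate}
The root is $(\conv A,A,1)$, with no base. A node with $\theta\ge\theta_0$ is \emph{terminal}. At every other node we will delete
\begin{equation}\label{eq:loss}
O(\eta^{1/30}FN)
\end{equation}
points and divide the rest among at most two children, whose parameters $\theta'$ satisfy $2^{1/3}\theta\le\theta'<1$.

Consider a non-terminal node. Here $N>1/\theta_0$ is large, $N^{-1/100}\le\eta<\theta_0^{1/100}$, and $\|Y\|\ll N^3$. The size $m=|Y|$ is $O(FN)$ and is at most $N^{1+o(1)}$. If $m\le\eta N$, delete $Y$. Otherwise $\|Y\|\le m^{3.04}$, so Proposition \ref{prop:lift} gives $Y^*$ and $T$. Passing to $Y^*$ costs at most $m^{0.96}\le\eta N$ points.

\medskip\noindent\textbf{Case 1:} $T>\eta N$.

Apply Proposition \ref{prop:lift}(b) with $\lambda=1/\eta$. After deleting at most $\eta m$ points, we get a set $Y'$ with a full-dimensional $\tau'$-cover $Z$, where $\tau'=\eta^3N\ge N^{0.97}$. By \eqref{eq:cover}, $\|Z\|\ll N^{2.03}$, and so $\|Z\|\le(\tau')^{5/2}$. The only child is $(D,Y',\tau')$. It has $\theta'=\theta^{0.03}$, and (ii) persists because $\theta$ has increased.

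\medskip\noindent\textbf{Case 2:} $T\le\eta N$.

A collinear subset of $Y$ has at most $N^{3/4+o(1)}$ points. Together with the definition of $F$, this shows that the points of $Y$ in any convex set of area $O(\eta^{1/10}N^3)$ can be deleted within the budget \eqref{eq:loss}. In particular, we may delete the points within distance $\eta^{1/5}$ of $O(1)$ segments in $D$. We will also use a simple observation: if $G'\subseteq G$ are convex, then a point of $G'$ is at least as close to $\partial G'$ as to $\partial G$.

Apply Lemma \ref{lem:prune} to $Y^*\subseteq D$ with $\delta=\eta^{1/3}$. This costs $O(\eta^{1/3}N)$ points. If the rest is collinear, delete it. Otherwise let $K$ be its convex hull. Every remaining point is within $\delta$ of $\partial K$.

If $D$ has no base, put $K^+=K$ and let $P=Q$ be a vertex of $K$. If $D$ has base $PQ$, put $K^+=\conv(K\cup\{P,Q\})$. In that case $K^+$ has vertices $P,Q,V_1,\dots,V_j$ in cyclic order, with $V_i\in K$. Delete the points within $\eta^{1/5}$ of the sides of the quadrilateral $PQV_1V_j$, which is a triangle if $j=1$. By (ii) and the observation, this deletes all points in the quadrilateral. The survivors lie in the polygon $V_1\dots V_j\subseteq K$. They are within $\delta$ of its boundary, but not of the side $V_1V_j$. So, with or without a base, all survivors are within $\delta$ of $\partial K^+$.

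Choose $R\in\partial K^+$ so that the chords $PR$ and $QR$ divide $K^+$ into the possibly degenerate triangle $PQR$ and two caps $D_1,D_2$ of equal area. Delete the points within $\delta$ of the sides of the triangle. By the observation, no point in the triangle survives. Let $Y_i$ be the set of survivors in $D_i$. Delete $Y_i$ if it is collinear or if $\Vol(D_i)\le\eta^{1/10}N^3$. Otherwise make $(D_i,Y_i,\tau)$ a child, with the chord as its base.

This child has $2^{1/3}\theta\le\theta'\le\eta^{-1/30}\theta<1$, and it inherits (i). By \ref{G2}, passing from the norm of $D$ to that of $D_i$ multiplies distances by at most $2\eta^{-1/10}$. Since $2\eta^{-1/10}\delta\le\eta^{1/5}$, property (ii) holds too. This completes the construction.

\medskip\noindent\textbf{Summing the losses.}
Suppose that we replace a cap of a convex polygon by a convex subset of the cap that contains its base. The result is again convex. Given an antichain in the tree, make the replacement $D\to K^+$ at every Case 2 node that is a proper ancestor of one of its members, starting from the root. This shows that the polygons of the antichain are caps, with disjoint interiors, of one convex polygon inside $\conv A$. By Lemma \ref{lem:caps},
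\begin{equation}\label{eq:antichain}
\sum N\ll\|A\|^{1/3}\qquad\text{over every antichain.}
\end{equation}
For each $j$, the nodes with $2^{-(j+1)/3}\le\theta<2^{-j/3}$ form an antichain. So the losses \eqref{eq:loss} add up to
\begin{equation}\label{eq:total}
O\bigl(\theta_0^{1/3000}F\|A\|^{1/3}\bigr).
\end{equation}
The terminal nodes also form an antichain. By (ii), the set $Y$ of each terminal node is strictly separated by a line from the union of the other terminal sets.

\medskip\noindent\textbf{The terminal nodes.}
If $N\le\theta_0^{-10}$, then $|Y|\ll N^3\le\theta_0^{-20}N$. We split $Y$ into $O(\theta_0^{-30})$ singletons, which are beads.

Otherwise $1<\theta_0N\le\tau<N$, so $Y$ has a cover $Z$ as in (i). If $Z$ lies in a plane, then $|Y|\le\tau^{5/6+o(1)}\ll\theta_0N$, and we delete $Y$. If $Z$ is full-dimensional, then $\|Z\|\ll N^2/\theta_0$ by \eqref{eq:cover}. Theorem \ref{thm:high} then gives $|Y|\ll\theta_0^{-1/2}N$. With $M=\theta_0^{-2}$, it also splits all but $O(\theta_0N)$ points of $Z$ into $\theta_0^{-O(1)}$ sets in convex position. We delete the small ones at a further cost of $\theta_0N$ points, so that each remaining set has size at least $\theta_0^{O(1)}N$. Since $\tau\ge\theta_0N$, the images of these sets are $\theta_0^{-O(1)}$-beads.

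In all cases $|Y|\ll\theta_0^{-20}N$. By \eqref{eq:antichain} and \eqref{eq:total},
\[
|A|\ll\bigl(\theta_0^{1/3000}F+\theta_0^{-20}\bigr)\|A\|^{1/3}.
\]
Apply this, with $\theta_0$ a small constant, to a subset attaining the maximum in the definition of $F$. (If that subset is collinear, use \eqref{eq:PZ} instead.) We get $F\ll1$, which is the last assertion of the theorem.

Finally, let $1/\theta_0$ be a sufficiently large constant power of $M$. Then at most $\|A\|^{1/3}/M$ points are deleted in total. Number the beads at each terminal node. For each $j$, the $j$-th beads of all terminal nodes form a necklace, and there are $M^{O(1)}$ values of $j$.
\end{proof}

\subsection{The integers}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $m=|A|$. We begin with an observation. Suppose that Proposition \ref{prop:lift} applies to $A$, and that every interval of length $\Delta$ contains at most $m/5$ elements of $A$. Let $a$ be a median of $A^*$. On each side of $a$, at least $m/4$ elements of $A^*$ are at distance at least $\Delta$ from $a$. So part (a) of the proposition gives
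\begin{equation}\label{eq:median}
T\ge m\Delta/(4n).
\end{equation}

To prove the upper bound, we may assume that $m=h(n)$, that $h(n')/(n')^{1/4}\le m/n^{1/4}$ for all $n'\le n$, and that $m$ is large. Then $m\ge n^{1/4}$, and we can take $\Delta=n/700$ in \eqref{eq:median}. Thus $T\gg m$. Part (b) with $\lambda=2$ and \eqref{eq:cover} give a non-averaging set $Z\subset\Z^2$ with $|Z|\ge m/3$ and $\|Z\|\ll n/m$. By Theorem \ref{thm:plane}, $m\ll(n/m)^{1/3}$, that is, $m\ll n^{1/4}$.

We turn to the structure. If $n$ is bounded or $M\ge n^{1/2000}$, split $A$ into singletons. If $m\le n^{1/4}/M$, delete $A$. In the remaining case Proposition \ref{prop:lift} applies, and $m^{0.96}=o(n^{1/4}/M)$. By the upper bound just proved, we can take $\Delta\gg m^4\ge n/M^4$ in \eqref{eq:median}. Hence $T\gg m/M^4$, and in particular $T>m^{0.96}$.

Apply part (b) with $\lambda$ a large constant multiple of $M$. All but $n^{1/4}/(3M)$ elements of $A$ then form a set with a $\tau$-cover $Z\subset\Z^2$, where
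\[
\tau\gg m/M^5,\qquad\|Z\|\ll n/\tau\ll M^6n^{3/4}.
\]
By Theorem \ref{thm:plane}, after deleting another $n^{1/4}/(3M)$ points, $Z$ splits into $M^{O(1)}$ sets which are $M^{O(1)}$-necklaces. At the same cost once more, we delete the small necklaces, so that each remaining necklace $X$ has $|X|\ge n^{1/4}/M^{O(1)}$. Then $\|X\|\le M^{O(1)}|X|^3$ and $\tau\gg|X|/M^5$. So $X$ is an $M^{O(1)}$-lift of its image in $A$.
\end{proof}

\subsection{A new family of examples}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $p\ge q\ge1$ be integers, and put $Q=48q^3$ and $R=3Qp^3q$. Cut $[p]$ into consecutive blocks of length $12q^2$, the last possibly shorter. Let $I$ be the union of the odd-numbered blocks. For $i\in I$, choose any $\lambda_i\in[Q]$ that is coprime to $Q$ and depends only on the block of $i$. Define
\[
A=\{Ri+y_{ij}:i\in I,\ j\in[q]\},\qquad y_{ij}=Q(i^2+j^2)+\lambda_ij.
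\]
Since $0<y_{ij}\le3Qp^2$, we have $|A|\ge pq/2$ and $A\subseteq[288(pq)^4]$.

Suppose that the element indexed by $(i_0,j_0)$ is the mean of $s\ge1$ others. Sums below run over the indices $(i,j)$ of these others. As $|\sum(y_{ij}-y_{i_0j_0})|<R$, both this sum and $\sum(i-i_0)$ vanish. Put
\[
J=\sum(j-j_0),\qquad E=\sum\bigl((i-i_0)^2+(j-j_0)^2\bigr)>0.
\]
Then
\begin{equation}\label{eq:example}
QE+2Qj_0J+\sum(\lambda_ij-\lambda_{i_0}j_0)=0,
\end{equation}
which gives $E\le3sq^2$. At most $8t$ nonzero vectors of $\Z^2$ have squared length at most $t$, so $E\ge s^2/16$. Hence $s\le48q^2$ and $E\le144q^4$. Every $i$ that occurs therefore satisfies $|i-i_0|\le12q^2$, and so lies in the block of $i_0$. Now \eqref{eq:example} shows that $Q$ divides $\lambda_{i_0}J$, and hence $J$. But $|J|<sq\le Q$, so $J=0$. Then \eqref{eq:example} gives $E=0$, a contradiction. Thus $A$ is non-averaging.

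We may assume that $n\ge288$. Take $p=q^5$, with $q$ maximal subject to $288q^{24}\le n$. Let $A'\subseteq A$ have more than $96Mq^5$ elements. Three of them, say $a_1<a_2<a_3$, have the same index $i$. So $a_3-a_1\le2Qq^2=96q^5$. The relation
\[
(a_3-a_2)a_1+(a_2-a_1)a_3=(a_3-a_1)a_2
\]
has at most $|A'|/M$ summands on each side, so it also holds in any $M$-lift of $A'$. Such a lift is not in convex position. Since $q^5\le n^{5/24}$, the theorem follows.
\end{proof}

The planar set $\{(i,y_{ij})\}$ runs along a parabola. For $i$ in an interval of length $q$ within a block, its points are a projection of the points $(i,j,i^2+j^2)$ of a paraboloid. So the beads here have size about $q^2$, which can be anything between $1$ and $|A|$.

\section{Asymptotics and limit shapes}\label{sec:asymp}

In this section we prove Theorem \ref{thm:asymp}. Let $d\ge3$ and $\alpha=\alpha_d$. We write points as $x=(y_x,z_x)\in\R^{d-1}\times\R$.

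\subsection{Tiles}

An \emph{$\eps$-tile} is a full-dimensional non-averaging set $Y\subset\R^d$ such that for every $a\in Y$ there is $p\in\R^{d-1}$ with
\begin{gather*}
\|y_a\|_\infty<\tfrac12+\eps,\qquad\bigl|z_a-\tfrac12|y_a|^2\bigr|<\eps,\qquad|p-y_a|<\eps,\\
\sum_{x\in Y}\bigl(p\cdot(y_x-y_a)-(z_x-z_a)\bigr)_+<\eps.
\end{gather*}
An affine map that is close enough to the identity, in terms of $\eps$, takes $\eps$-tiles to $2\eps$-tiles.

Let $\nu$ be the invariant probability measure on the space of unimodular lattices in $\R^d$. For such a lattice $\Lambda$, let $f_{\eps,R}(\Lambda)$ be $R^{-d\alpha}$ times the largest size of an $\eps$-tile contained in a translate of $R^{-1}\Lambda$, or $0$ if there is none. This function is lower semicontinuous. For $\eps\le1$ it is $O(1)$, by Theorem \ref{thm:high}. Define
\[
\kappa_d=\lim_{\eps\to0}\ \limsup_{R\to\infty}\int f_{\eps,R}\,d\nu.
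\]
The limit in $\eps$ exists by monotonicity.

Suppose that, in some orthonormal coordinates, a convex body $L$ is locally the region above the graph of a Lipschitz convex function $\varphi$. In this chart, $\as_L$ is $(\det\nabla^2\varphi)^{1/(d+1)}\,dy$. Fix a positive definite matrix $H$. At a point $w$ where $\varphi$ is differentiable, put
\[
\Phi_{w,\rho}(y,z)=\left(\frac{H^{1/2}(y-w)}{\rho},\ \frac{z-\varphi(w)-\nabla\varphi(w)\cdot(y-w)}{\rho^2}\right).
\]
This map takes $r^{-1}\Z^d$ to a translate of $R^{-1}\Lambda_{w,\rho}$. Here $\Lambda_{w,\rho}$ is a unimodular lattice independent of $r$, and $R^d=r^d\rho^{d+1}(\det H)^{-1/2}$. A unit cube in the new $y$-coordinates has volume $b=\rho^{d-1}(\det H)^{-1/2}$ in the old ones, and
\begin{equation}\label{eq:scale}
R^{d\alpha}=r^{d\alpha}\,b\,(\det H)^{1/(d+1)}.
\end{equation}

We use the equidistribution of expanding horospheres \cite[Proposition 2.2.1]{KM}. It says that if $\Lambda$ is a fixed lattice and $p\in\R^{d-1}$ has an absolutely continuous law, then the image of $\Lambda$ under $(y,z)\mapsto(y/\rho,(z-p\cdot y)/\rho^2)$, rescaled to covolume $1$, converges in law to $\nu$ as $\rho\to0$. So if $w$ is random and $\nabla\varphi(w)$ has an absolutely continuous law, then $\Lambda_{w,\rho}$ converges in law to $\nu$.

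By the stability of tiles, there is a function between $f_{\eps,R}$ and $f_{2\eps,R}$ whose Lipschitz constant depends only on $\eps$ and $d$. Here the metric is induced by a right-invariant metric on $\mathrm{SL}_d(\R)$. Weak convergence is uniform over uniformly bounded, uniformly Lipschitz functions. Hence, as $\rho\to0$ and uniformly in $R$,
\begin{equation}\label{eq:equi}
\mathbb Ef_{\eps,R}(\Lambda_{w,\rho})\le\int f_{2\eps,R}\,d\nu+o(1),\qquad
\mathbb Ef_{2\eps,R}(\Lambda_{w,\rho})\ge\int f_{\eps,R}\,d\nu-o(1).
\end{equation}

\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
Let $A_r\subseteq K\cap r^{-1}\Z^d$ be non-averaging. Suppose that the measures $r^{-d\alpha}\sum_{a\in A_r}\delta_a$ converge weakly to $\mu\ne0$ along a sequence $r\to\infty$. Then $\mu\le\kappa_d\as_L$ for some convex body $L\subseteq K$.
\end{lemma}

\begin{proof}
By \eqref{eq:PZ}, a hyperplane contains $o(r^{d\alpha})$ points of $A_r$. So Theorem \ref{thm:high} gives
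\begin{equation}\label{eq:mu}
\mu(D)\ll\Vol(D)^\alpha\qquad\text{for every bounded convex set $D$.}
\end{equation}
Apply Theorem \ref{thm:high} with $M=\log r$, and replace $A_r$ by the resulting subset. This does not change $\mu$. Pass to a subsequence along which $\conv A_r$ converges to some $L$. By \eqref{eq:mu}, $L$ has positive volume.

Each $a\in A_r$ lies on the base of a cap of $\conv A_r$ that contains $r^{o(1)}$ points and has volume at most $r^{-d+o(1)}$. The height of this cap is at most $r^{-1+o(1)}$. Two things follow, uniformly in $a$. First, every limit of these points and base hyperplanes is a point of $\partial L$ with a supporting hyperplane there. Second,
\begin{equation}\label{eq:heights}
\text{the heights of the points of $A_r$ above the base sum to $o(1)$.}
\end{equation}
In particular, $\mu$ is supported on $\partial L$. We work in a chart as above and regard $\mu$ as a measure in the variable $y$.

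We first show that $\mu$ is absolutely continuous. Cover a compact part of the chart by a grid of cubes of side $\rho$. On the cube with centre $w$, the function $\varphi$ differs from an affine function supporting it at $w$ by at most
\[
\omega_w=\sum_{i=1}^{d-1}\bigl(\varphi(w+d\rho e_i)+\varphi(w-d\rho e_i)-2\varphi(w)\bigr).
\]
Second differences telescope along the lines of the grid (compare \cite[Lemma 2]{PZ}), so $\sum_w\omega_w\ll_\varphi\rho^{3-d}$. By \eqref{eq:mu} and H\"older's inequality, any $J$ of the cubes have total measure
\[
\ll\sum(\rho^{d-1}\omega_w)^\alpha\ll_\varphi J^{1-\alpha}\rho^{2\alpha}=(J\rho^{d-1})^{1-\alpha}.
\]
Thus $\mu$ vanishes on compact null sets, and so it has a density $g$.

By Alexandrov's theorem, at almost every $w$ there is a Hessian $H_w$ such that all subgradients of $\varphi$ at $y$ equal $\nabla\varphi(w)+H_w(y-w)+o(|y-w|)$. Let $w$ also be a Lebesgue point of $g$. Take $H=H_w+tI$ with $t>0$. For small $\rho$, the graph over the unit cube in the coordinates $\Phi_{w,\rho}$ has height $O(1)$. So \eqref{eq:mu} gives $g(w)\ll(\det H)^{1/(d+1)}$. Letting $t\to0$, we see that $g(w)=0$ if $\det H_w=0$.

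Suppose now that the lemma fails. Then there is $\kappa'>\kappa_d$ such that $g(w)>\kappa'(\det H_w)^{1/(d+1)}>0$ on a set $W$ of positive measure. Fix $\kappa''\in(\kappa_d,\kappa')$ and $\eps>0$. Shrink $W$ so that $H_w$ is very close to a fixed positive definite $H$ on $W$, and so that the Alexandrov expansion and Lebesgue differentiation are uniform on $W$. Then the following hold for all small $\rho$ and all $w\in W$, in the coordinates $\Phi_{w,\rho}$. Over $[-\frac12,\frac12]^{d-1}$, the graph and its subgradients are within $\eps/2$ of those of $|y|^2/2$. Also, this part of the graph has $\mu$-measure greater than $\kappa''b(\det H)^{1/(d+1)}$.

Fix such $\rho$ and $w$. By \eqref{eq:heights} and the convergence of the base hyperplanes, the points of $\Phi_{w,\rho}(A_r)$ with $\|y\|_\infty<\frac12$ and $|z-|y|^2/2|<\eps$ form an $\eps$-tile for large $r$. By \eqref{eq:scale}, $\liminf_rf_{\eps,R}(\Lambda_{w,\rho})\ge\kappa''$.

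Let $w$ be uniform in $W$. The derivative of $\nabla\varphi$ is invertible on $W$, so $\nabla\varphi(w)$ has an absolutely continuous law by the area formula. Apply Fatou's lemma and \eqref{eq:equi}, and then let $\rho\to0$. This gives $\limsup_R\int f_{2\eps,R}\,d\nu\ge\kappa''$. Since $\eps$ was arbitrary, this contradicts $\kappa''>\kappa_d$.
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lem:lower}
Let $L\subset\operatorname{int}K$ be a smooth convex body of positive curvature. Then $K\cap r^{-1}\Z^d$ contains a non-averaging set of size at least $(\kappa_d\as(L)-o(1))r^{d\alpha}$.
\end{lemma}

\begin{proof}
Fix a small $\eps>0$. Choose a relatively compact open set $\mathcal U$ of lattices with $\nu(\mathcal U)>1-\eps$. Fix a large $R$ with $\int f_{\eps,R}\,d\nu\ge\kappa_d-\eps$. If $R$ is large enough and $\Lambda\in\mathcal U$, then any translate of $R^{-1}\Lambda$ can be moved to any other by a translation so short that it takes $2\eps$-tiles to $4\eps$-tiles.

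Choose finitely many disjoint compact pieces of $\partial L$ carrying all but $\eps$ of its affine surface area. We require each piece to be a graph over a cube on which $H^{-1/2}(\nabla^2\varphi)H^{-1/2}$ is within $\eps$ of the identity, for some fixed $H$.

Let $r$ be large. On each piece, determine $\rho$ from $R^d=r^d\rho^{d+1}(\det H)^{-1/2}$, so that $\rho\to0$ as $r\to\infty$. Take a uniformly random translate of the grid $(1+\eps^{1/4})\rho H^{-1/2}\Z^{d-1}$. Keep those grid points $w$ whose centred grid cell lies in the cube and for which $\Lambda_{w,\rho}\in\mathcal U$. For each of them, choose $Y_w\subset r^{-1}\Z^d$ of size $R^{d\alpha}f_{2\eps,R}(\Lambda_{w,\rho})$ such that $\Phi_{w,\rho}(Y_w)$ is a $4\eps$-tile or is empty. Let $A$ be the union of all the sets $Y_w$ over all pieces. Then $A\subset K$ for large $r$. By \eqref{eq:scale} and \eqref{eq:equi}, some choice of the grids gives
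\[
|A|\ge\bigl(\kappa_d\as(L)-O_L(\eps^{1/4})\bigr)r^{d\alpha}.
\]

It remains to show that $A$ is non-averaging. Let $a\in Y_w$ and use the coordinates $\Phi_{w,\rho}$. Let $u(x)=p\cdot(y_x-y_a)-(z_x-z_a)$ be the function from the definition of a tile. Its positive parts on $Y_w$ sum to less than $4\eps$.

Let $x$ belong to another tile of the same piece, and put $t=|y_x-y_a|\ge\eps^{1/4}-8\eps$. Both $a$ and $x$ are within vertical distance $O(\eps)$ of the graph. The Hessian of the graph is within $\eps$ of the identity, and $p$ is within $O(\eps)$ of its gradient at $y_a$. Hence
\[
u(x)\le O(\eps)(1+t)-t^2/3<-4\eps.
\]
The other pieces are at a fixed positive distance in the original coordinates. By strict convexity, $u(x)\to-\infty$ uniformly over their points as $r\to\infty$.

Thus $u$ has a negative sum on every subset of $A$ that is not contained in $Y_w$. Since $u(a)=0$, every subset of $A$ with mean $a$ lies in $Y_w$, and $Y_w$ is non-averaging. Letting $\eps\to0$ proves the lemma.
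\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asymp}]
The supremum defining $\as^*(K)$ can be restricted to bodies as in Lemma \ref{lem:lower}. Indeed, $\as(L)$ is the integral over the sphere of the curvature function of $L$ raised to the power $d/(d+1)$ \cite[Section 10.5]{Sch}. Shrink $L$ slightly, mollify its support function and add a small ball. The Hessians of the support functions converge almost everywhere, so by Fatou's lemma no affine surface area is lost in the limit.

Lemma \ref{lem:lower} therefore gives the lower bound in the asymptotic formula. The measures in Lemma \ref{lem:upper} have bounded mass by Theorem \ref{thm:high}, so that lemma and compactness give the upper bound. The convex hull of the lattice points in a ball of radius $r$ has $\gg r^{d\alpha}$ vertices \cite{BL2}, and hence $\kappa_d>0$.

Finally, let $\mu$ be a limit measure of asymptotically extremal sets. It has mass $\kappa_d\as^*(K)$, and $\mu\le\kappa_d\as_L$ for some $L\subseteq K$ by Lemma \ref{lem:upper}. This forces $\as(L)=\as^*(K)$ and $\mu=\kappa_d\as_L$.
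\end{proof}

\end{document}
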